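\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Car}{\mathrm{Car}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{notations}[theorem]{Notations}

\begin{document}

\title[Hasse--Witt operators in Kummer towers]
{Non-vanishing of Hasse--Witt operators\\ in Kummer towers}
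\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G17, 11G25, 11J91, 11B37}

\begin{abstract}
Let $V$ be a smooth projective $n$-fold over a number field with
$H^n(V,\cO)\neq0$. For $n\geq3$ it is an open problem whether Frobenius acts
by a nonzero map on $H^n(V\bmod p,\cO)$ for infinitely many primes $p$.
Let $g:Y\to\PP^1$ be any family with $n$-dimensional total space and a
maximally degenerate fibre at infinity, and let $Y_N$ be a smooth projective
model of $y^N=g$. We solve the problem for $Y_N$, in every dimension and for
all large $N$. More precisely, given $\eps>0$ and $N$ large enough, Frobenius
has rank at least $N^{1-\eps}$ on $H^n(Y_N\bmod p,\cO)$ for all $p$ outside a
set of upper logarithmic density at most $\eps$. This space has dimension
$O(N)$. The result applies to every Laurent polynomial $g$ whose Newton
polytope has the origin in its interior. It follows from a general bound for
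the large primes that divide both $Nk+a$ and the $k$-th coefficient of a
$G$-function.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $V$ be a smooth projective variety of pure dimension $n$ over a number
field $K$. At a prime $\wp$ of good reduction, Frobenius induces a $p$-linear
endomorphism of $H^n(V_\wp,\cO)$, the \emph{Hasse--Witt operator}. For a large
rational prime $p$ we write $\hw(V,p)$ for the least rank of this operator at
the primes $\wp\mid p$. We study $\hw(V,p)$ when $V$ is fixed and $p$ varies.

We begin with the conjectures and the known results.
Musta\c{t}\u{a} and Srinivas \cite{MS11} conjecture that the Hasse--Witt
operator is bijective for infinitely many $\wp$. Srinivas and Takagi
\cite{ST17} state the weaker conjecture that it is not nilpotent for
infinitely many $\wp$, provided that $H^n(V,\cO)\ne0$. Both contain the
following \emph{non-vanishing problem}: if $H^n(V,\cO)\neq0$, is the
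Hasse--Witt operator nonzero for infinitely many $\wp$?

\begin{theorem}[Srinivas--Takagi \cite{ST17}, following Ogus \cite{Og82}]
If $n\le 2$ and $H^n(V,\cO)\neq0$, then the Hasse--Witt operator is not
nilpotent for infinitely many $\wp$.
\end{theorem}

The proof uses that a trace of Frobenius which is divisible by $p$ and has
size $O(p^{n/2})$ can take only boundedly many values. This fails for
$n\geq3$, and there the non-vanishing problem is open. One can answer it for
varieties dominated by Fermat varieties and for some varieties built from
curves and surfaces. The recent preprint \cite{Ram26} shows that a positive
proportion of primes are ordinary for Ramanujan's $\Delta$, by comparing the
size and the $2$-adic order of an explicit determinant. Much more is known
about the \emph{generic} member of a family in characteristic $p$, see
\cite{Il90} for complete intersections and \cite{Bl26} for abelian covers of
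the line. These generic results do not apply to the reductions of a given
variety.

We treat Kummer towers of any dimension. Let $Y$ be smooth, projective and
geometrically connected of dimension $n\ge2$ over $K$, and let $g:Y\to\PP^1$
be a nonconstant morphism. After blowing up we assume that
$E=g^{-1}(\infty)_{\mathrm{red}}$ has simple normal crossings. We call $g$
\emph{maximally degenerate} if, over $\bar K$, some form
$\omega\in H^0(Y,\Omega^n(\log E))$ has nonzero residue at a point where $n$
components of $E$ meet. For $N\ge1$ let $Y_N$ be a smooth projective variety,
possibly disconnected, whose ring of rational functions is
$$
K(Y)[y]/(y^N-g).
$$
For large $p$, the number $\hw(Y_N,p)$ does not depend on the model. We
measure a set $S$ of primes by its upper logarithmic density
$$
\bar\delta(S)=\limsup_{x\to\infty}\frac1{\log x}
\sum_{p\in S,\ p\le x}\frac{\log p}{p}.
$$
The set of all primes has density $1$.

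\begin{theorem}\label{T:main}
Let $g:Y\to\PP^1$ be maximally degenerate and let $\eps>0$. For every
sufficiently large $N$ there is a set $S$ of primes with
$\bar\delta(S)\le\eps$ such that
$$
\hw(Y_N,p)\geq N^{1-\eps}\qquad\text{for all } p\notin S.
$$
In particular, the non-vanishing problem has a positive answer for all but
finitely many of the varieties $Y_N$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorem assumes no genericity, complex multiplication or
automorphy. Its exponent is best possible, because $\dim H^n(Y_N,\cO)=O(N)$ by
Lemma \ref{L:forms}.
\item We do not prove the conjectures of \cite{MS11} or \cite{ST17} for $Y_N$.
Frobenius permutes the eigenspaces of $\mu_N$. We show that it is nonzero on
many of them, but not that it is nonzero along a whole orbit. We also do not
compute how large $N$ has to be.
\end{enumerate}
\end{remark}

\begin{examples}\label{EX:main}
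The following are maximally degenerate, as we check in Lemma \ref{L:examples}.
\begin{enumerate}
\item[(a)] Every family whose monodromy around $\infty$, acting on $H^{n-1}$
of a smooth fibre, has a Jordan block of size $n$ with eigenvalue $1$. This
includes Calabi--Yau pencils with a point of maximally unipotent monodromy at
$\infty$, and fibre powers of an elliptic surface with a multiplicative fibre
at $\infty$. The fibre over $0$ is arbitrary.
\item[(b)] A suitable compactification of every Laurent polynomial in $n\ge2$
variables whose Newton polytope has the origin in its interior.
\end{enumerate}
\end{examples}

The arithmetic behind Theorem \ref{T:main} concerns sequences. We call
$c:\Z_{\ge0}\to\Q$ a \emph{$G$-sequence} if $\sum c(k)z^k$ is a $G$-function.
This means that $c$ satisfies a nontrivial linear recurrence with polynomial
coefficients, and that $|c(k)|$ and the common denominator of
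$c(0),\dots,c(k)$ grow at most exponentially. We call $c$ \emph{nondegenerate}
if it does not vanish identically on any infinite arithmetic progression. For
positive integers $N,a$ put
\begin{equation}\label{E:G}
G_{c,N,a}(X)=\sum_{1\le k\le X}\ \sum_{\substack{p>X,\ p\mid Nk+a\\ p\mid c(k)}}\log p .
\end{equation}
If the condition $p\mid c(k)$ is dropped and $\gcd(a,N)=1$, the sum is about
$X\log N$. The next theorem says that this condition is rarely met.

\begin{theorem}\label{T:gcd}
Let $c$ be a nondegenerate $G$-sequence and let $\eps>0$. There is a constant
$C=C(c,\eps)$ such that for all positive integers $N$ and $a$ we have
$$
\limsup_{X\to\infty}\frac{G_{c,N,a}(X)}{X}\le\eps\log N+C .
$$
\end{theorem}

The $G$-sequences form a ring. So the theorem also applies to nondegenerate
polynomial expressions in them, for instance to determinants.

Here is an application to character sums. Let $\chi_p$ be the Teichm\"uller
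character of $\F_p^*$, extended by zero, and let $\CT$ denote the constant
term.

\begin{corollary}\label{C:sums}
Let $g\in\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ be such that $\CT(g^k)$ is
nondegenerate, and let $\eps>0$. Let $J_N(p)$ be the set of $1\le j<N$ for
which
$$
\sum_{x\in(\F_p^*)^n}\chi_p(g(x))^{\lfloor jp/N\rfloor}
$$
is not a $p$-adic unit. If $N$ is large enough, then
$\sum_{j\in J_N(p)}1/j\le\eps\log N$ for all $p$ outside a set $S$ with
$\bar\delta(S)\le\eps$.
\end{corollary}

To prove Theorem \ref{T:gcd} we read $p\mid Nk+a$ as a congruence between $k$
and the fixed rational number $t=-a/N$. We construct a polynomial in $k$ and
in the shifts of $c$, subject to few linear conditions at the points
$t,t+1,t+2,\dots$. Its values at integers are then divisible by the primes
counted in \eqref{E:G}. If there were too many such primes, too many values
would vanish.

The scheme of this argument is Siegel's method, with a zero estimate modelled
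on Shidlovskii's lemma \cite{Sh89}. The conclusion is an analogue for
recurrences of Bombieri's principle \cite{Bo81} that a relation among values
of $G$-functions which holds at enough places bounds the height of the
argument. Congruences between distant terms of a sequence were used in a
similar way by Ruzsa \cite{Ru71} and by Perelli and Zannier \cite{PZ84}. The
gain from an argument with a large denominator also occurs in Beukers' work on
$p$-adic Hurwitz zeta values \cite{Be08}.

\begin{notations}
The letter $p$ always denotes a prime. For $u\in\Q$ we write $p\mid u$ if
$\ord_pu>0$, and this includes $u=0$. We write $\|u\|$ for the distance from a
real number $u$ to $\Z$. The constants $C_0,C_1,\dots$ never depend on $N$ or
$a$. Terms $o(\cdot)$ refer to $X\to\infty$ or $m\to\infty$ with everything
else fixed. They may depend on $N$ and $a$, and so may the meaning of ``$X$ is
large''.
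\end{notations}

\noindent{\bf Plan of the article.}
Section \ref{S:toolbox} collects facts on $G$-sequences. Section
\ref{S:estimates} proves a height estimate and a zero estimate. In Section
\ref{S:aux} we construct the auxiliary sequence, prove Theorem \ref{T:gcd},
and restate it prime by prime. Section \ref{S:cartier} attaches to $g$ a
$G$-sequence which detects the Hasse--Witt operators of all the $Y_N$.
Theorem \ref{T:main} and Corollary \ref{C:sums} are proved in Section
\ref{S:proof}.

\section{$G$-sequences: a toolbox}\label{S:toolbox}

\subsection{Recurrences}
Sums and products of $G$-sequences are $G$-sequences. So are periodic
sequences and the sequences $k\mapsto c(ek+i)$.

Let $\cG$ be the ring of finite sums of terms $z^\alpha(\log z)^lF(z)$, where
$\alpha\in\Q$, $l\in\Z_{\ge0}$ and $F$ is a $G$-function over $\bar\Q$. It is
stable under $d/dz$ and contains all power series algebraic over $\bar\Q(z)$.
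We use the following result, see \cite[\S3]{An00} and \cite{DGS94}.

\begin{theorem}[Andr\'e, Chudnovsky, Katz]\label{T:ACK}
A differential operator of minimal order annihilating a nonzero $G$-function
is Fuchsian and has rational exponents at every point. It has a basis of
solutions at $0$ contained in $\cG$.
\end{theorem}

Let $c$ be a $G$-sequence with infinitely many nonzero terms. We normalize the
minimal operator of $\sum c(k)z^k$ as
$$
L=\sum_{i=0}^{\rho}z^iL_i\Big(z\frac{d}{dz}\Big),
\qquad L_i\in\Z[x],\quad L_0L_\rho\neq0 .
$$
Then $\sum_iL_i(k-i)c(k-i)=0$ for $k\ge\rho$, and so $\rho\geq1$. The roots of
$L_0$ are the exponents at $0$, hence are rational. Let $\bc(k)$ be the column
vector $(c(k),\dots,c(k+\rho-1))$. For large $k$ the recurrence reads
$$
\bc(k+1)=A(k)\bc(k),
$$
where the companion matrix $A(x)$ has entries in $L_0(x+\rho)^{-1}\Z[x]$. Put
$$
A_h(x)=A(x+h-1)\cdots A(x+1)A(x),\qquad A_0(x)=1 .
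$$

\subsection{Irreducible sequences}
Identify two rational sequences if they agree for all large $k$. The resulting
ring of germs is reduced and contains $\Q(x)$, and the shift $\sigma$ is an
automorphism of it. Put
$$
R(c)=\Q(x)[c,\sigma c,\dots,\sigma^{\rho-1}c].
$$
Since $L_0L_\rho\ne0$, this subring is stable under $\sigma$ and
$\sigma^{-1}$. We call $c$ \emph{irreducible} if it has infinitely many
nonzero terms and $R(c)$ is a domain. An irreducible sequence is
nondegenerate. Indeed, if $c$ vanishes on a progression of difference $e$,
then $c\cdot\sigma c\cdots\sigma^{e-1}c=0$.

\begin{lemma}\label{L:classes}
Let $c$ be a $G$-sequence with infinitely many nonzero terms. There is $e\ge1$
such that each of the sequences $c_i(k)=c(ek+i)$, $0\le i<e$, is irreducible
or eventually zero.
\end{lemma}

\begin{proof}
The ring $R=R(c)$ is reduced and Noetherian, and $\sigma$ permutes its minimal
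primes. Choose $e$ so that $\sigma^e$ fixes each of them. For each minimal
prime $\mathfrak p$ choose finitely many sequences generating it, and let
$Z(\mathfrak p)$ be their set of common zeros. Since
$\sigma^e\mathfrak p=\mathfrak p$, every large $k\in Z(\mathfrak p)$ has
$k+e\in Z(\mathfrak p)$. The product of the minimal primes is zero, so every
large $k$ lies in some $Z(\mathfrak p)$.

Let $I_i\subset R$ be the ideal of germs that vanish on the class $i\bmod e$.
We have just seen that every $I_i$ contains a minimal prime. Also
$\bigcap_iI_i=0$, so some $I_i$ is contained in a minimal prime, and is
therefore equal to it. The shift permutes the $I_i$ transitively, so all of
them are prime. If $c_i$ is not eventually zero, then $R(c_i)$ is a subring of
$R/I_i$.
\end{proof}

\subsection{Large primes in a progression}

\begin{lemma}\label{L:AP}
Consider $M$ consecutive terms of an arithmetic progression of integers with
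difference $N\geq1$. Suppose that they are nonzero and at most $H$ in absolute
value. Then the largest divisor of their product composed of primes $p>M$ is
at most $(3NH/M)^M$.
\end{lemma}

\begin{proof}
If $p\nmid N$, at least $\lfloor M/p^l\rfloor$ of the terms are divisible by
$p^l$. So the product is divisible by the part of $M!$ prime to $N$. This part
has no prime factor above $M$, and it is at least $M!/N^M\ge(M/3N)^M$. The
product itself is at most $H^M$ in absolute value.
\end{proof}

\section{Estimates of heights and zeros}\label{S:estimates}

In this section $c$ is an irreducible $G$-sequence.

\subsection{The recurrence at a rational point}

\begin{proposition}\label{P:height}
There are an integer $b\geq1$ and a constant $C_0\geq 1$, depending only on
$c$, with the following property. Let $t\in\Q$ have denominator $N$, where
$N\nmid b$. Then the matrices $A_h(t)$, $0\le h\le m$, are defined. Their
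entries, and a common denominator of all these entries, are bounded in
absolute value by
$$
\exp\big(C_0m\log(2N)+o(m)\big).
$$
\end{proposition}

\begin{proof}
Let $\varphi_1,\dots,\varphi_\nu\in\cG$ be a basis of solutions of $L$. Since
$L$ is Fuchsian with rational exponents, their Wronskian is a constant times a
product of rational powers of linear functions. So its inverse lies in $\cG$.
Variation of constants gives $\psi_1,\dots,\psi_\nu\in\cG$ such that
\begin{equation}\label{E:variation}
L\Big(\sum_i\varphi_i\int\psi_if\,dz\Big)=f
\end{equation}
for every formal Puiseux series $f$. Choose $b$ so that $\frac1b\Z$ contains
the roots of $L_0$ and all exponents of $z$ occurring in the $\varphi_i$ and
$\psi_i$. As $t\notin\frac1b\Z$, the matrices $A_h(t)$ are defined.

A given column of $A_h(t)$ has the form $(u(h),\dots,u(h+\rho-1))$, where
$$
\sum_iL_i(t+h-i)u(h-i)=0\qquad(h\ge\rho).
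$$
Hence $U=\sum_{h\ge0}u(h)z^{t+h}$ satisfies $LU=z^tq(z)$ for some $q\in\Q[z]$
of degree less than $\rho$. Apply \eqref{E:variation} with $f=z^tq$, and
integrate term by term using
$$
\int z^{\beta-1}(\log z)^l\,dz
=z^\beta\sum_{j=0}^l\frac{(-1)^j\,l!}{(l-j)!}\,
\frac{(\log z)^{l-j}}{\beta^{j+1}} .
$$
Every $\beta$ that occurs lies in $t+\frac1b\Z$, so it is nonzero. The
resulting solution differs from $U$ by a solution of $L$ with exponents in
$t+\frac1b\Z$. Such a solution is zero. Therefore
$U=\sum_i\varphi_i\int\psi_iz^tq\,dz$.

It follows that for $h<m+\rho$ the number $u(h)$ is a sum of $O(m)$ terms.
Each is the product of a bounded integer, a coefficient of $q$, coefficients
of index $O(m)$ of two $G$-functions from a fixed finite list, and a bounded
power of some $1/\beta$ with $|\beta|\le m+O_t(1)$. The coefficients of the
$G$-functions contribute $\exp(O(m))$ to the size and to the common
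denominator, with a constant independent of $t$. Also $|1/\beta|\le bN$.

It remains to bound the least common multiple of the nonzero integers
$bN\beta$. They lie among $M=2bm+O_t(1)$ consecutive terms of a progression
with difference $N$, all nonzero and at most $NM$ in absolute value. The
primes $p\le M$ contribute at most $(NM)^{\pi(M)}=\exp(M+o(m))$, by the prime
number theorem. The other primes contribute at most $(3N^2)^M$, by Lemma
\ref{L:AP}.
\end{proof}

\subsection{A zero estimate}
Let $T=(T_0,\dots,T_{\rho-1})$ be variables. For $w\ge0$ let $R_w\subset R(c)$
be the image of the space $\Q(x)[T]_{\le w}$ of polynomials of degree at most
$w$ under $T_i\mapsto\sigma^ic$. It is stable under $\sigma$. Fix $w$, put
$r=\dim_{\Q(x)}R_w$, and choose monomials $\mu_1,\dots,\mu_r$ of degree at
most $w$ whose images form a basis of $R_w$.

\begin{proposition}\label{P:zero}
There are $k_1\geq1$ and $C_1$, depending only on $c$ and the $\mu_\alpha$,
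with the following property. Let $P_1,\dots,P_r\in\Q[x]$ have degree less than
$D$ and not all be zero, and put
$F(k)=\sum_\alpha P_\alpha(k)\mu_\alpha(\bc(k))$. Then at most $rD+C_1$
integers $k\ge k_1$ satisfy
$$
F(k)=F(k+1)=\dots=F(k+r-1)=0 .
$$
\end{proposition}

\begin{proof}
Let $\mu(k)$ be the column vector of the $\mu_\alpha(\bc(k))$. There are a
matrix $B(x)$ over $\Q(x)$ and an integer $k_1$ such that, for all integers
$k\ge k_1$, the matrix $B$ is regular at $k$ and $\mu(k+1)=B(k)\mu(k)$. For a
row vector $v\in\Q(x)^r$ put $\tau v=v(x+1)B(x)$. With $P=(P_1,\dots,P_r)$ we
then have
$$
F(k+i)=(\tau^iP)(k)\,\mu(k)\qquad(k\ge k_1,\ i\geq0).
$$
Let $W$ be the $\Q(x)$-span of all the $\tau^iP$, and let $l=\dim W\le r$.
Then $\tau W\subset W$, and $P,\tau P,\dots,\tau^{l-1}P$ is a basis of $W$.
Choose a nonzero $l\times l$ minor of the matrix with these rows. Its
numerator has degree at most $rD+C_1$, where $C_1$ depends only on $B$.

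Suppose that $k\ge k_1$ is not a zero of this minor and that $F(k+i)=0$ for
$0\le i<r$. By Cramer's rule, every $v\in W$ regular at $k$ is a combination
of the basis with coefficients regular at $k$. So we have
\begin{equation}\label{E:orth}
v(k)\mu(k)=0\quad\text{for every $v\in W$ regular at $k$.}
\end{equation}
If $v\in W$ is regular at $k+1$, then $\tau v\in W$ is regular at $k$ and
$v(k+1)\mu(k+1)=(\tau v)(k)\mu(k)$. Thus \eqref{E:orth} passes from $k$ to
$k+1$, and so to all larger integers. Taking $v=P$ shows that $F$ is
eventually zero. This contradicts the linear independence of the $\mu_\alpha$
in $R_w$.
\end{proof}

\section{The auxiliary sequence and common prime divisors}\label{S:aux}

\subsection{Reductions and parameters}
We prove Theorem \ref{T:gcd} in the first three subsections. Let $e$ be as in
Lemma \ref{L:classes}. Since $c$ is nondegenerate, every $c_i$ is irreducible.
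We have
$$
G_{c,N,a}(X)\le\sum_{0\le i<e}G_{c_i,\,eN,\,Ni+a}(X)+o(X).
$$
So we may assume that $c$ is irreducible. We may also assume that $0<\eps<1$,
and that $\gcd(a,N)=1$, because for large $X$ a common factor of $a$ and $N$
does not affect \eqref{E:G}.

For large $X$, a prime $p>X$ divides at most one of the numbers $Nk+a$ with
$1\le k\le X$. So each prime is counted at most once in \eqref{E:G}, and
$$
G_{c,N,a}(X)\le\sum_{p\le NX+a}\log p\le 2(NX+a).
$$
This proves the theorem for bounded $N$. From now on $N$ is large in terms of
$c$ and $\eps$, and
$$
t=-a/N .
$$

The numbers $r_w=\dim R_w$ grow at most polynomially in $w$. We can therefore
fix $w\ge1$ such that
$$
r:=r_w\quad\text{and}\quad s:=r_w-r_{w-1}\quad\text{satisfy}\quad s\le\eps r .
$$
Since $R(c)$ is a domain, $cR_{w-1}$ has codimension $s$ in $R_w$. Its inverse
image in $\Q(x)[T]_{\le w}$ also has codimension $s$. This inverse image has a
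basis $\Gamma_1,\Gamma_2,\ldots\in\Z[x][T]$ in which each element is divisible
by $T_0$ or maps to zero in $R(c)$.

Enlarge $k_1$ so that, for all $k\geq k_1$, the basis elements of the second
kind vanish at $(k,\bc(k))$ and $L_0(k+\rho)\neq0$. As $N$ is large, we have
$N\nmid b$, and the polynomials $\Gamma_i(t;T)$ are linearly independent over
$\Q$. They span a subspace $J_t$ of codimension $s$ in $\Q[T]_{\le w}$.

Fix integers $\kappa\ge2C_0w+1$ and $\Lambda\ge r\kappa/\eps$. For a large
integer $X$ put
$$
m=\lfloor X/\Lambda\rfloor,\qquad D=\kappa m .
$$
Then $2m\le D$ and $rD\le\eps X$.

\subsection{Construction}

\begin{lemma}\label{L:siegel}
There is a nonzero polynomial
$$
\Phi(x;T)=\sum_{\alpha=1}^r\sum_{i=0}^{D-1}\xi_{\alpha,i}\binom xi\mu_\alpha(T),
\qquad\xi_{\alpha,i}\in\Z,
$$
with $\log\max|\xi_{\alpha,i}|\le6\eps m\log(2N)+o(m)$, such that
\begin{equation}\label{E:conditions}
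\Phi(t+h;A_h(t)T)\in J_t\qquad(0\le h<m).
\end{equation}
\end{lemma}

\begin{proof}
The subspace $J_t$ is defined by $s$ integral linear forms that do not depend
on $m$. So \eqref{E:conditions} is a system of $sm$ linear equations in $rD$
unknowns. The number $\binom{t+h}{i}$ has denominator dividing $N^{2i}$ and
absolute value at most $2^{m+D+O_t(1)}$. By Proposition \ref{P:height} we can
clear denominators and obtain integer coefficients bounded by some $H$ with
\begin{align*}
\log H&\le 2D\log N+(m+D)\log2+2C_0wm\log(2N)+o(m)\\
&\le3D\log(2N)+o(m).
\end{align*}
Siegel's lemma gives a nonzero integral solution bounded by
$(rDH)^{sm/(rD-sm)}$. The exponent here is at most $2\eps m/D$.
\end{proof}

Put $F(k)=\Phi(k;\bc(k))$, and let $d$ be the common denominator of the $c(k)$
with $k\le3X+\rho$. Then $\log d=O(X)$. For $0\le k\le3X$ we have
$\binom ki\le2^{3X}$. So for these $k$ and for large $X$,
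\begin{equation}\label{E:size}
d^wF(k)\in\Z,\qquad |d^wF(k)|\le\exp\big(6\eps m\log(2N)+C_2X\big).
\end{equation}
The polynomial $L_0$ splits into linear factors over $\Q$. Hence there is
$C_3\geq1$ such that no prime $p>C_3X$ divides any of the integers
$L_0(k+\rho)$ with $k_1\le k\le3X$.

For $k_1\le k\le X$ let $\Pi(k)$ be the set of primes $p>C_3X$ such that
$$
p\nmid d,\qquad p\mid Nk+a,\qquad p\mid c(k).
$$
For all other $k$ let $\Pi(k)$ be empty.

\begin{lemma}\label{L:divide}
Let $X$ be large. If $p\in\Pi(k)$ and $0\le h<m$, then $p\mid F(k+h)$.
\end{lemma}

\begin{proof}
Fix a nonzero maximal minor of the coefficient matrix of the $\Gamma_i(t;T)$.
As $p>X$ and $X$ is large, this minor and $N$ are $p$-adic units. We have
$t\equiv k\pmod p$. By the choice of $C_3$, the matrices $A_h(t)$ and $A_h(k)$
are $p$-integral and congruent modulo $p$. The coefficients of $\Phi$ are
$p$-integral because $p>D$. So \eqref{E:conditions} and Cramer's rule give
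$$
\Phi(t+h;A_h(t)T)=\sum_i\beta_i\Gamma_i(t;T),\qquad\beta_i\in\Z_{(p)} .
$$
The vector $\bc(k)$ is $p$-integral because $p\nmid d$. Substituting it for
$T$, we obtain
$$
F(k+h)=\Phi(k+h;A_h(k)\bc(k))\equiv\sum_i\beta_i\Gamma_i(k;\bc(k))\pmod p .
$$
Each $\Gamma_i(k;\bc(k))$ is zero or a $p$-integral multiple of $c(k)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:gcd}}
Put
$$
\ell(k)=\sum_{p\in\Pi(k)}\log p,\qquad \Sigma(k)=\sum_{0\le h<m}\ell(k-h).
$$
Each prime is counted at most once in \eqref{E:G}. So the primes $p\le C_3X$,
the primes dividing $d$, and the indices $k<k_1$ together contribute at most
$C_4X$ when $X$ is large. Thus
\begin{equation}\label{E:compare}
G_{c,N,a}(X)\le\sum_k\ell(k)+C_4X=\frac1m\sum_{1\le k\le2X}\Sigma(k)+C_4X .
\end{equation}

The sets $\Pi(k)$ are disjoint. By Lemma \ref{L:divide} and \eqref{E:size}, we
have $F(k)=0$ whenever $\Sigma(k)>6\eps m\log(2N)+C_2X$. Moreover
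$|\Sigma(k+1)-\Sigma(k)|\le\log(NX+a)$. So if
\begin{equation}\label{E:heavy}
\Sigma(k)>6\eps m\log(2N)+C_2X+r\log(NX+a),
\end{equation}
then $k\geq k_1$ and $F$ vanishes at $k,\dots,k+r-1$. By Proposition
\ref{P:zero}, at most $\eps X+C_1$ integers $k$ satisfy \eqref{E:heavy}.

The indices that contribute to a given $\Sigma(k)$ lie in a block of $m$
consecutive integers in $[1,X]$. So Lemma \ref{L:AP} gives, for every $k$,
$$
\Sigma(k)\le m\log\big(3N(NX+a)/m\big)\le m(2\log N+C_5).
$$
In \eqref{E:compare} we use this bound for the $k$ satisfying \eqref{E:heavy},
and the negation of \eqref{E:heavy} for the other $k$. We obtain
$$
\limsup_{X\to\infty}\frac{G_{c,N,a}(X)}X
\le\eps(2\log N+C_5)+12\eps\log(2N)+2C_2\Lambda+C_4 .
$$
The right side is at most $14\eps\log N+C$. Replacing $\eps$ by $\eps/14$
completes the proof. \qed

\subsection{The estimate at a typical prime}

\begin{proposition}\label{P:primes}
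Let $c$ be a nondegenerate $G$-sequence and let $\eta>0$. Put
$$
W_N(p)=\sum_{\substack{1\le j<N\\ p\mid c(\lfloor jp/N\rfloor)}}\frac1j .
$$
For all large $N$, the set $S=\{p: W_N(p)\ge\eta\log N\}$ has
$\bar\delta(S)\le\eta$.
\end{proposition}

\begin{proof}
Let $p>N$ and $1\le j\le N/2$. Put $k=\lfloor jp/N\rfloor\geq1$ and
$a=jp-Nk$, so that $1\le a<N$. The triple $(p,k,a)$ determines $j$. If
$p\mid c(k)$, then $\log p$ is counted in $G_{c,N,a}(X)$ for all real $X$ with
$k\le X<p$. Also
$$
\int_k^p\frac{dX}{X^2}\ \ge\ \frac{N}{jp}-\frac1p\ \ge\ \frac N{2jp}.
$$
The indices $j>N/2$ contribute at most $1$ to $W_N(p)$. Therefore
$$
\frac N2\sum_{N<p\le x}\frac{\log p}{p}\,\big(W_N(p)-1\big)
\le\sum_{a=1}^{N-1}\int_1^xG_{c,N,a}(X)\frac{dX}{X^2}.
$$
Theorem \ref{T:gcd} with $\eps=\eta^2/3$ now gives
$$
\limsup_{x\to\infty}\frac1{\log x}\sum_{p\le x}\frac{\log p}p\,W_N(p)
\le\frac23\eta^2\log N+2C+1 .
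$$
For large $N$ the right side is at most $\eta^2\log N$, and the claim follows.
\end{proof}

\section{Residues and the Cartier operator}\label{S:cartier}

\subsection{Maximal degenerations}

\begin{lemma}\label{L:examples}
The families in Examples \ref{EX:main} are maximally degenerate.
\end{lemma}

\begin{proof}
(a) The Jordan block gives a nonzero invariant class of weight $0$ in the
limit mixed Hodge structure. By the local invariant cycle theorem
\cite[Chapter 11]{PS08}, we get $W_0H^{n-1}(E)\neq0$. The group $H^{n-1}(Y)$
is pure of positive weight, so $W_0H^n_c(Y\setminus E)\ne0$. By duality,
$\mathrm{Gr}^W_{2n}H^n(Y\setminus E)\neq0$. This quotient has type $(n,n)$, so
the space $F^nH^n(Y\setminus E)=H^0(Y,\Omega^n(\log E))$ maps onto it. A form
whose $n$-fold residues all vanish has class in $W_{2n-1}$, see
\cite[Chapter 4]{PS08}. Hence some form has a nonzero $n$-fold residue.

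(b) Take a smooth projective toric compactification whose fan refines the
normal fan of the Newton polytope. Since the origin is interior, $g$ has a
pole along every toric divisorial valuation. Near a fixed point $P$ of the
torus, $1/g$ is a unit times a monomial that vanishes on all $n$ boundary
components. Blow up away from $P$ until $g$ is a morphism and $E$ has simple
normal crossings. The form $dx_1\cdots dx_n/(x_1\cdots x_n)$ has at most
simple poles, and they lie only along toric valuations. So it belongs to
$H^0(Y,\Omega^n(\log E))$. Its residue at $P$ is $\pm1$.
\end{proof}

\subsection{The sequence of residues}
Let $g$ be maximally degenerate, and let $\omega$ have nonzero residue at the
$n$-fold point $P$ of $E$. Enlarging $K$ does not change $\hw(Y_N,p)$ for
large $p$. So we assume that $\omega$, $P$ and the components of $E$ are
defined over $K$. In local coordinates $x_1,\dots,x_n$ at $P$ defining these
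components, we have
$$
g=u\,x^{-\mathbf e},\qquad
\omega=v\,\frac{dx}{x},\qquad
\frac{dx}x:=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},
$$
where $\mathbf e\in\Z_{\geq1}^n$ and $u,v\in K[[x_1,\dots,x_n]]$ are algebraic
units. Let $\gamma(k)$ be the coefficient of $x^{k\mathbf e}$ in $u^kv$, that
is, the residue of $g^k\omega$ at $P$. Put
$$
c_g(k)=\mathrm{Norm}_{K/\Q}\,\gamma(k).
$$
This sequence depends neither on $N$ nor on $p$. For Laurent polynomials, the
last assertion of the next proposition is a theorem of Duistermaat and van der
Kallen \cite{DK98}, and we use their idea of analytic continuation.

\begin{proposition}\label{P:residues}
The $\gamma(k)$ are integral outside a fixed finite set of primes, and $c_g$
is a $G$-sequence. It has infinitely many nonzero terms.
\end{proposition}

\begin{proof}
By Eisenstein's theorem there is an integer $M\geq1$ with
$M^{k+1}\gamma(k)\in\cO_K$ for all $k$. The series $u$ and $v$ converge near
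$0$ under every complex embedding, so all conjugates of $\gamma(k)$ grow at
most exponentially.

Fix an embedding $K\subset\C$ and a small torus $\mathbf T=\{|x_i|=\delta\}$
around $P$. For large $|z|$ we have
$$
I(z):=\sum_{k\ge0}\gamma(k)z^{-k-1}
=\frac1{(2\pi i)^n}\int_{\mathbf T}\frac{\omega}{z-g}.
$$
For fixed $x_2,\dots,x_n$ the integrand is holomorphic at $x_1=0$. Its poles
in the disc $|x_1|<\delta$ are simple, and as $x_2,\dots,x_n$ vary they sweep
out an $(n-1)$-cycle $Z(z)$ in the fibre $g^{-1}(z)$. By the residue theorem,
$I(z)$ is a nonzero constant times the period $\int_{Z(z)}\omega/dg$. So $I$
satisfies a Picard--Fuchs equation, and $\gamma$ satisfies a linear recurrence
with polynomial coefficients. The same then holds for the conjugates of
$\gamma$ and for their product. Hence $c_g$ is a $G$-sequence.

Suppose that $\gamma(k)=0$ for all large $k$. Since $\gamma(0)\ne0$, the
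function $I$ is a nonzero polynomial in $1/z$ without constant term. By
Hardt's theorem \cite[Theorem 9.3.2]{BCR98}, the map $g$ is semialgebraically
trivial over some interval $(0,z_0]$ of regular values. Transport the class of
$Z(z)$ to the fibre over $z_0$ along a path of regular values, and represent
it there by a semialgebraic cycle $Z$. By analytic continuation, the periods
of the transported cycles are still given by the same multiple of $I$.

The trivialization turns $Z\times(0,z_0]$ into a semialgebraic chain of
dimension $n$ in the compact manifold $Y(\C)$. Such a chain has finite volume.
So the integral of $\omega$ over $Z\times[z_1,z_0]$ stays bounded as
$z_1\to0$. But this integral is a nonzero constant times
$\int_{z_1}^{z_0}I(z)\,dz$, which is unbounded. This is a contradiction.
\end{proof}

\subsection{Regular forms on the covers}

\begin{lemma}\label{L:forms}
There is $0<\lambda\le1$, independent of $N$, such that $y^{-a}\omega$ is a
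regular form on $Y_N$ for every integer $a$ with $0<a<\lambda N$. Moreover,
$\dim H^n(Y_N,\cO)=O(N)$.
\end{lemma}

\begin{proof}
A rational $n$-form on a smooth projective complex variety is regular if and
only if it is square integrable. So, for a rational $n$-form $\omega'$ on $Y$,
the form $y^{-a}\omega'$ is regular if and only if
$\int_Y|g|^{-2a/N}|\omega'|^2<\infty$.

Take $\omega'=\omega$. The integral converges near $E$ for every $a>0$,
because $g$ has a pole along each component of $E$ and $\omega$ has
logarithmic poles. It converges away from $E$ when $a/N$ is less than the log
canonical threshold $\lambda$ of the divisor $g^*(0)$.

The space $H^0(Y_N,\Omega^n)$ is spanned by regular forms $y^{-a}\omega'$ with
$0\le a<N$. By the criterion above, the poles of such an $\omega'$ are bounded
by $g^*(\infty)$. Serre duality gives the last assertion.
\end{proof}

\begin{proposition}\label{P:cartier}
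Fix $N$ and let $p$ be large. Then $\hw(Y_N,p)$ is at least the number of
$1\le j<N$ for which $k=\lfloor jp/N\rfloor$ satisfies
$$
0<jp-Nk<\lambda N\qquad\text{and}\qquad p\nmid c_g(k).
$$
\end{proposition}

\begin{proof}
Let $\wp\mid p$. For large $p$ all our data have good reduction at $\wp$, and
the forms of Lemma \ref{L:forms} reduce to regular forms. The Hasse--Witt
operator is Serre dual to the Cartier operator $\Car$ on regular $n$-forms, so
the two have the same rank. Let $j$ be as in the statement and put $a=jp-Nk$.
Modulo $\wp$ we have
$$
\Car(y^{-a}\omega)=\Car(y^{-jp}g^k\omega)=y^{-j}\,\Car(g^k\omega).
$$
On Laurent expansions at $P$, the Cartier operator is given by
$$
\Car\Big(\sum_\nu b_\nu x^\nu\frac{dx}x\Big)
=\sum_\nu b_{p\nu}^{1/p}x^\nu\frac{dx}x .
$$
So $\Car(g^k\omega)$ is a rational form on $Y_\wp$ with residue
$(\gamma(k)\bmod\wp)^{1/p}$ at $P$. This residue is nonzero, because
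$\gamma(k)$ is integral at all primes above $p$ and its norm is a $p$-adic
unit. The functions $y^{-j}$ with $1\le j<N$ are linearly independent over the
function field of $Y_\wp$. Hence the forms $\Car(y^{-a}\omega)$ obtained from
the different $j$ are linearly independent.
\end{proof}

\section{Proof of the main theorem and its corollary}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume $\eps<1/2$. By Proposition \ref{P:residues} and Lemma
\ref{L:classes}, there are integers $0\le i<e$ such that $k\mapsto c_g(ek+i)$
is irreducible. Define $c(k)=c_g(k)$ if $k\equiv i\pmod e$, and $c(k)=1$
otherwise. Then $c$ is a nondegenerate $G$-sequence. Put
$$
\alpha=\lambda/e,\qquad\eta=\alpha\eps/10 .
$$
Call $j$ \emph{admissible} for $p$ if the fractional part of $jp/(eN)$ lies in
the interval $(i/e,\,i/e+\alpha)$. In this case $k=\lfloor jp/N\rfloor$
satisfies $k\equiv i\pmod e$ and $0<jp-Nk<\lambda N$.

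We first show that most primes have many admissible $j$. Put
$Q=\lceil12/\alpha\rceil$. Let $S_1$ be the set of primes such that
$\|qp/(eN)\|<N^{-1/4}$ for some $1\le q\le Q$. These primes lie in
$O(N^{3/4})$ classes modulo $eN$. By Mertens' theorem for arithmetic
progressions, $\bar\delta(S_1)=O(N^{3/4}/\varphi(eN))$. This is at most
$\eps/2$ for large $N$.

Let $p\notin S_1$ and put $J=\lfloor\sqrt N\rfloor$. Let $j$ run through any
block of $J$ consecutive integers. By the Erd\H{o}s--Tur\'an inequality, the
points $jp/(eN)$ modulo $1$ have discrepancy at most
$$
\frac3Q+\frac3J\sum_{q\le Q}\frac{N^{1/4}}q,
$$
which is at most $\alpha/2$ for large $N$. So the block contains at least
$\alpha J/2$ admissible integers. Divide the integers in $[N^{1-\eps},N)$ into
such blocks, omitting fewer than $J$ of them at the end. Within a block, $1/j$
varies by a factor of at most $2$. Hence, for large $N$,
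\begin{equation}\label{E:admissible}
\sum_{\substack{N^{1-\eps}\le j<N\\ j\text{ admissible}}}\frac1j
\ \ge\ \frac\alpha4\big(\eps\log N-O(1)\big)\ \ge\ 2\eta\log N .
\end{equation}

Let $S_2$ be the set of primes with $W_N(p)\geq\eta\log N$, where $W_N$ is
formed with the sequence $c$. By Proposition \ref{P:primes}, we have
$\bar\delta(S_2)\le\eta\le\eps/2$ for large $N$. Let $p\notin S_1\cup S_2$.
Remove from the sum in \eqref{E:admissible} all $j$ with
$p\mid c(\lfloor jp/N\rfloor)$. The remaining sum is at least
$\eta\log N\ge1$, and each of its terms is at most $N^{\eps-1}$. So at least
$N^{1-\eps}$ indices remain, and they all satisfy the conditions of
Proposition \ref{P:cartier}.

The theorem therefore holds with $S$ equal to the union of $S_1$, $S_2$ and
the finitely many primes excluded in Proposition \ref{P:cartier}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sums}]
The sequence $c(k)=\CT(g^k)$ is a $G$-sequence. Indeed, it is integral and
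exponentially bounded, and its generating series is a period of a rational
form. Let $M\geq1$ bound the absolute values of the exponents in $g$. If
$1\le k<(p-1)/M$, the only monomial of $g^k$ with all exponents divisible by
$p-1$ is the constant one. So
$$
\sum_{x\in(\F_p^*)^n}\chi_p(g(x))^k\equiv(-1)^nc(k)\pmod p .
$$
For large $p$ this applies to $k=\lfloor jp/N\rfloor$ whenever
$1\le j\le N/(2M)$. The other $j<N$ have $\sum1/j\le2M$. Thus
$\sum_{j\in J_N(p)}1/j\le W_N(p)+2M$, and we conclude by Proposition
\ref{P:primes} with $\eta=\eps/2$.
\end{proof}

\end{document}
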